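\documentclass{siamltex}
\usepackage{amsmath,amssymb}

\providecommand{\dd}{\mathrm{d}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\Def}{Def}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{A Positive Lyapunov Exponent For The Stochastic Navier-Stokes Equations On Ellipsoids}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-dimensional Navier-Stokes equations with additive white-in-time noise are studied on a triaxial ellipsoid close to the round sphere.
The top Lyapunov exponent, which is negative for weak noise, is shown to be strictly positive on a range of larger noise amplitudes.
This establishes Eulerian chaos for the partial differential equation itself, without Galerkin truncation.
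The proof combines a splitting into an Euler flow and an Ornstein-Uhlenbeck process with an estimate that keeps solutions of the linearised equation at low frequencies.
\end{abstract}

\pagestyle{myheadings}
\thispagestyle{plain}
\markboth{A POSITIVE LYAPUNOV EXPONENT}{STOCHASTIC NAVIER-STOKES EQUATIONS ON ELLIPSOIDS}

\section{Introduction}
Sensitive dependence on initial data is one of the basic features of a stirred fluid, and one of the hardest to prove.
For randomly forced flows in two dimensions, the long-time statistics are well understood, see \cite{HM06,HM08,KS}.
Ergodicity, however, does not tell us whether two nearby velocity fields driven by the same force separate.
This is decided by the sign of the top Lyapunov exponent, and its positivity is known as Eulerian chaos; see \cite{ICM} for a survey of the problem.

Bedrossian, Blumenthal and Punshon-Smith proved chaos for the motion of fluid particles \cite{Lag}, and developed a method for weakly damped equations of Euler type in finite dimensions \cite{BBPS}.
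With it, Bedrossian and Punshon-Smith \cite{BPS} obtained Eulerian chaos for Galerkin truncations of the stochastic Navier-Stokes equations.
The method uses the sum of all Lyapunov exponents, which equals $-\infty$ once the truncation is removed.
For the full equations on the torus, Hairer, Punshon-Smith, Rosati and Yi \cite{HPRY} proved a finite, but negative, lower bound on the top exponent under nondegenerate noise.
Unique ergodicity of associated projective processes has recently been obtained in \cite{LLL,PSR}.
To our knowledge, positivity of the exponent for the uniquely ergodic, white-forced equations has not been shown for any domain, viscosity or noise.

We prove it for flows on the surface of a triaxial ellipsoid at distance of order $\delta$ from the unit sphere.
The noise has a power law spectrum, and there is no deterministic force.
With unit viscosity and noise amplitude $\kappa\delta^2$, the exponent is negative for small $\kappa$, and positive if $\kappa$ is large and $\delta$ is then chosen small.
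Hence, every sufficiently round ellipsoid of this family exhibits a transition to chaos as the viscosity is lowered.
The result concerns a window of viscosities.
It does not cover the limit of vanishing viscosity on a fixed surface, nor the flat torus.

Our weighted bounds resemble those in D\"orsek's analysis of numerical schemes \cite{Doersek}.
He splits the equations into a deterministic flow and an Ornstein-Uhlenbeck process, assigning dissipation to the noise so that both parts are stable for the Gaussian weight of \cite{HM08}.
If the noise receives all of the dissipation, the deterministic part is the Euler flow and leaves the weight invariant.
The resulting bounds do not depend on how fast that flow runs.
We exploit this in two singular limits.
As $\delta\to0$, the three modes closest to rigid rotations obey the equations of a damped, randomly forced rigid body, in the spirit of the amplitude equations of \cite{BH}.
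As $\kappa\to\infty$, the shear of the Euler part makes this rigid body chaotic.
The second step is in essence an instance of \cite{BBPS}; see also \cite{BG} for the underlying mechanism.

The main difficulty is that positivity of a Lyapunov exponent need not survive a perturbation.
Gaussian noise causes rare large excursions, after which a tangent vector might remain at high frequencies and decay at an arbitrarily large rate.
That noise should prevent this is the high-frequency instability of \cite{HR,HPRY}.
We need a stronger statement: up to a probability smaller than any power of $\delta$, the vector returns to the three slowest modes.
We obtain it by modifying the velocity on a very short time interval while keeping its past and its future fixed.

Section~\ref{sec:setting} introduces the equations and derives the weighted bounds.
Section~\ref{sec:freq} contains the frequency estimates for the linearisation.
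The main result, Theorem~\ref{thm:main}, is proved in Section~\ref{sec:main}, and Section~\ref{sec:concl} lists what remains open.

\section{The stochastic Navier-Stokes equations on ellipsoids}
\label{sec:setting}
Fix pairwise distinct real numbers $a_1,a_2,a_3$ with sum zero.
Let $\Sigma_\delta\subset\R^3$ be the ellipsoid with semi-axes $1+\delta a_i$, with induced metric $g$ and Gauss curvature $K$.
We write $\mathbb{L}^2$ for the square integrable, divergence-free tangent fields, with norm $\norm{\cdot}$ and scalar product $\langle\cdot,\cdot\rangle$, and $P$ for the orthogonal projection onto $\mathbb{L}^2$.
The deformation tensor $\Def u$ is the symmetric part of $\nabla u$.
With the viscous term derived from the stress tensor, as in \cite{EM}, the Stokes operator and the nonlinearity are
\[
	Au:=-2P\dv\Def u=\Delta_Hu-2P(Ku),\qquad B(u,v):=P\nabla_uv,
\]
where $\Delta_H\ge0$ is the Hodge Laplacian.
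Thus $\langle Au,u\rangle=2\norm{\Def u}^2$.
Let $(\phi_k)_{k\ge1}$ be an orthonormal basis of eigenfields of $A$, with eigenvalues $\alpha_1\le\alpha_2\le\cdots$.
The spaces $\mathbb{H}^s$ carry the norms $\norm{u}_s:=\norm{(1+A)^{s/2}u}$.
Uniformly for small $\delta$, these are equivalent to the Sobolev norms, and $1+\alpha_k\ge ck$.

Given an integer $m\ge6$, $\kappa>0$ and a cylindrical Wiener process $W$ on $\mathbb{L}^2$, consider
\begin{equation}
	\label{eq:sns}
	\dd u=-Au\,\dd t-B(u,u)\,\dd t+\sigma\,\dd W,\qquad \sigma:=\kappa\delta^2(1+A)^{-(m+1)/2}.
\end{equation}
Unless stated otherwise, constants may depend on the $a_i$, on $m$ and on a compact subinterval of $(0,\infty)$ containing $\kappa$.
They never depend on time or on $\delta$, which is always assumed to be small enough.

Set $L_uv:=B(u,v)+B(v,u)$ and $\beta(\xi;u,v):=\int_{\Sigma_\delta}(\Def\xi)(u,v)$.
Integration by parts gives
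\begin{equation}
	\label{eq:ibp}
	\langle L_uv,\xi\rangle=-2\beta(\xi;u,v),\qquad \langle L_uv,v\rangle=\beta(u;v,v).
\end{equation}
In particular, $L_u^*\xi=-2P((\Def\xi)u)$, and for $0\le s\le m$,
\begin{equation}
	\label{eq:prod}
	\norm{L_uv}_{s-1}\le C\norm{u}_m\norm{v}_s,\qquad
	\norm{L_u^*\xi}_s\le C\norm{u}_m\norm{\Def\xi}_{H^s}.
\end{equation}

Let $\Pi$ be the orthogonal projection onto the span of $\phi_1,\phi_2,\phi_3$, and $u^\perp:=u-\Pi u$.
The next proposition contains all that we need to know about the geometry.
Its proof is a computation with spherical harmonics, given in the appendix.

\begin{proposition}
	\label{prop:geom}
	We have $c\delta^2\le\alpha_1\le\alpha_3\le C\delta^2$ and $\alpha_4\ge3$.
	The range of $\Pi$ has an orthonormal basis $e_1,e_2,e_3$ with the following properties.

	{\rm(i)} In every Sobolev norm, $\Def e_i=O(\delta)$ and $L_{e_i}e_j=O(\delta)$.

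	{\rm(ii)} There are a symmetric positive definite matrix $\Gamma$ and nonzero numbers $c_1,c_2,c_3$ with sum zero, all independent of $\delta$, such that, with $e_y:=\sum_iy_ie_i$ and
	\[
		b(y):=(c_1y_2y_3,\;c_2y_3y_1,\;c_3y_1y_2),
	\]
	we have $\langle Ae_i,e_j\rangle=\delta^2\Gamma_{ij}+O(\delta^3)$ and $\beta(e_i;e_y,e_y)=\delta b_i(y)+O(\delta^2|y|^2)$.

	{\rm(iii)} Let $f_{ij}:=\delta^{-1}P((\Def e_i)e_j)$, $i,j=1,2,3$.
	There is a constant $\gamma>0$ such that, whenever $\xi_{ij}\in\mathbb{H}^5$ satisfy $\norm{\xi_{ij}-f_{ij}}_5\le\gamma$,
	\[
		\norm{\rho}^2\le C\norm{\rho}_1\max_{i,j}\norm{P((\Def\xi_{ij})\rho)}\quad\text{for all $\rho\in\mathbb{H}^1$}.
	\]
\end{proposition}

Since $A$ is positive with compact inverse, $\langle B(u,v),v\rangle=0$, and Ladyzhenskaya's inequality holds on $\Sigma_\delta$, the usual theory applies to \eqref{eq:sns}, see \cite[Chapter~2]{KS}.
Solutions exist globally and are unique, they are obtained path by path after subtracting the stochastic convolution, and there is an ergodic invariant measure $\mu$.
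As all modes are forced, the argument of \cite[Section~3.1]{GMR} shows that $\mu$ is unique.
We shall not use this, as our estimates hold for any choice of $\mu$.
From now on, $u$ is a stationary solution with law $\mu$.

Similarly to \cite{Doersek}, write the generator of \eqref{eq:sns} as $\mathcal{G}_1+\mathcal{G}_2$, where $\mathcal{G}_1$ belongs to the Euler equation $\dot u=-B(u,u)$ and $\mathcal{G}_2$ to the Ornstein-Uhlenbeck equation
\begin{equation}
	\label{eq:ou}
	\dd z=-Az\,\dd t+\sigma\,\dd W.
\end{equation}
The weight suited to our scaling is $\psi_\eta(u):=\exp(\eta\delta^{-2}\norm{u}^2)$.

\begin{lemma}
	\label{lem:weight}
	There is a constant $\eta>0$ with $\E\psi_\eta(u(t))\le C$. Moreover,
	\begin{equation}
		\label{eq:balance}
		\E\norm{\Def u(t)}^2+\E\norm{u^\perp(t)}_1^2\le C_0\kappa^2\delta^4,
	\end{equation}
	where $C_0$ does not depend on $\kappa$.
\end{lemma}
\begin{proof}
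	Conservation of energy gives $\mathcal{G}_1\psi_\eta=0$.
	We have $\alpha_1\ge c\delta^2$, $\norm{\sigma}\le\kappa\delta^2$ and $\tr\sigma^2=\kappa^2\delta^4\sum_k(1+\alpha_k)^{-m-1}$.
	Hence, if $\eta\kappa^2\le c/2$,
	\begin{align*}
		\mathcal{G}_2\psi_\eta
		&=\eta\delta^{-2}\bigl(-2\langle Au,u\rangle+\tr\sigma^2+2\eta\delta^{-2}\norm{\sigma u}^2\bigr)\psi_\eta\\
		&\le\eta(C\delta^2-c\norm{u}^2)\psi_\eta\le\delta^2(C'-\psi_\eta).
	\end{align*}
	By It\^o's formula and localisation, the Markov semigroup satisfies $P_t\psi_\eta\le e^{-\delta^2t}\psi_\eta+C'$.
	Invariance implies $\int\min(\psi_\eta,n)\,\dd\mu\le\int\min(P_t\psi_\eta,n)\,\dd\mu$.
	Letting $t\to\infty$ and then $n\to\infty$ proves the first claim.
	The second follows from the energy balance $2\E\langle Au,u\rangle=\tr\sigma^2$ and $\alpha_4\ge3$.
\qquad\end{proof}

\begin{lemma}
	\label{lem:mom}
	The paths of $u$ are continuous in $\mathbb{H}^m$, and for every $p\ge1$,
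	\[
		\E\sup_{s\in[t,t+1]}\norm{u(s)}_m^p\le C_p\delta^p.
	\]
\end{lemma}
\begin{proof}
	By stationarity, we may take $t=1$.
	Let $z$ solve \eqref{eq:ou} with $z(0)=0$.
	As $\sum_k(1+\alpha_k)^{-3/2}\le C$, the factorisation method \cite[Chapter~5]{DZ} shows that $z$ is continuous in $\mathbb{H}^m$, with $\E\sup_{[0,2]}\norm{z}_m^p\le C_p\delta^{2p}$.
	Together with Lemma~\ref{lem:weight}, the energy identity and the Burkholder-Davis-Gundy inequality, this gives $\E X^p\le C_p\delta^p$ for $X:=\sup_{[0,2]}(\norm{u}+\norm{z}_m)$.

	The vorticity $\omega$ of $v:=u-z$ satisfies
	\[
		\partial_t\omega+u\cdot\nabla(\omega+\curl z)=\Delta\omega+2\curl(Kv).
	\]
	Therefore $\frac{\dd}{\dd t}\norm{\omega}^2+\norm{\nabla\omega}^2\le CX^2(1+X)^2$.
	Since $\norm{\omega}^2\le CX\norm{\nabla\omega}$, comparison with a Riccati equation yields $\norm{\omega(t)}^2\le CX^2(t^{-1}+1+X)$.
	This bounds $\norm{u}_1$ on $[1/2,2]$.
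	For $s\ge1$, we have $\norm{B(u,u)}_{s-5/4}\le C\norm{u}_s^2$, and $e^{-tA}$ maps $\mathbb{H}^{s-5/4}$ to $\mathbb{H}^{s+1/2}$ with norm at most $Ct^{-7/8}$ for $t\le2$.
	The variation of constants formula for $v$ thus gains half a derivative on a slightly shorter interval.
	After $2m-2$ steps, we obtain continuity and $\sup_{[1,2]}\norm{u}_m\le CX(1+X)^C$.
\qquad\end{proof}

The derivative $J_{s,t}$ of the stochastic flow is the solution operator of
\begin{equation}
	\label{eq:lin}
	\dot\rho=-A\rho-L_u\rho.
\end{equation}
For a nonzero solution, put $\hat\rho:=\rho/\norm{\rho}$, $Q:=\langle A\hat\rho,\hat\rho\rangle$ and $N:=1+Q=\norm{\hat\rho}_1^2$.
By \eqref{eq:ibp},
\begin{equation}
	\label{eq:growth}
	\frac{\dd}{\dd t}\log\norm{\rho}=-Q-\beta(u;\hat\rho,\hat\rho)\le1-N+C\norm{u}_m.
\end{equation}
Kingman's subadditive ergodic theorem therefore defines the \emph{top Lyapunov exponent}
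\begin{equation}
	\label{eq:lyap}
	\lambda:=\lim_{t\to\infty}\frac1t\E\log\norm{J_{0,t}}_{L(\mathbb{L}^2)}\in[-\infty,\infty),
\end{equation}
and $t^{-1}\log\norm{J_{0,t}}_{L(\mathbb{L}^2)}\to\lambda$ almost surely.

In what follows, $\rho(t):=J_{0,t}e_1$.
The classical computation for the Dirichlet quotient \cite{BT} gives $\dot N=-2\norm{(A-Q)\hat\rho}^2-2\langle(A-Q)\hat\rho,L_u\hat\rho\rangle$, and so
\begin{equation}
	\label{eq:dq}
	\dot N\le-\norm{(A-Q)\hat\rho}^2+\norm{L_u\hat\rho}^2\le C\norm{u}_m^2N.
\end{equation}
Hence, almost surely, $N$ is locally bounded and $\rho$ never vanishes.

Finally, suppose that $\norm{u}_m\le U$ on $[s,t]$, where $U\ge1$ and $U^2(t-s)\le1$.
By \eqref{eq:prod}, the energy estimate for the adjoint of \eqref{eq:lin} bounds its solution operator on $\mathbb{H}^{k+2}$ by a constant for $1\le k\le5$.
Integrating the adjoint equation then yields
\begin{equation}
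	\label{eq:adj}
	\norm{J_{s,t}^*\xi-\xi}_k\le CU(t-s)\norm{\xi}_{k+2},\qquad 1\le k\le5.
\end{equation}

\section{Frequency estimates for the linearised equations}
\label{sec:freq}
The first lemma says that $\rho$ is unlikely to be almost orthogonal to a field $\xi$, unless it is also almost orthogonal to $(\Def\xi)\phi$.
It plays the role of Norris' lemma \cite{Norris}, but holds at a single time and allows $\xi$ to depend on the future.

\begin{lemma}
	\label{lem:bracket}
	Let $s\ge0$, $0<\eps\le\delta$ and $\tau:=\eps^6$.
	Let $\phi$ be deterministic with $\norm{\phi}_m\le\eps^{-1}$, and let $\xi$ be a measurable function of $u|_{[s+\tau,\infty)}$ with $\norm{\xi}_3\le\eps^{-1}$. Then
	\[
		\Prob\Bigl(|\langle\xi,\rho(s+\tau)\rangle|\le\eps^{20}\norm{\rho(s)},\ \ |\beta(\xi;\phi,\rho(s))|\ge\eps\norm{\rho(s)}\Bigr)\le C\eps.
	\]
\end{lemma}
\begin{proof}
	The event has the form $\{u\in\mathcal{E}\}$ for a measurable set $\mathcal{E}$ of paths.
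	Let $G$ be the event that $\norm{u}_m<\eps^{-1}$ on $[s,s+\tau]$.
	By Lemma~\ref{lem:mom}, $\Prob(G^c)\le C\eps$.
	Choose a smooth $\chi\ge0$ supported in $(s,s+\tau)$ with $\int\chi=1$, $\chi\le C\tau^{-1}$ and $|\chi'|\le C\tau^{-2}$.
	For $0\le r\le\eps^{16}$, solve
	\[
		\dot\zeta=-A\zeta-L_u\zeta-r\chi B(\zeta,\zeta),\qquad\zeta(s)=\phi,
	\]
	up to the stopping time $\theta:=\inf\{t\ge s\colon\norm{u(t)}_m\ge\eps^{-1}\}\wedge(s+\tau)$.
	The process $\zeta$ is adapted, and by \eqref{eq:prod},
	\[
		\frac{\dd}{\dd t}\norm{\zeta}_m^2+\norm{\zeta}_{m+1}^2\le C(\eps^{-2}+\norm{\zeta}_m^2)\norm{\zeta}_m^2.
	\]
	As $\tau=\eps^6$, the solution exists on $[s,\theta]$ and satisfies
	\begin{equation}
		\label{eq:zeta}
		\sup_{[s,\theta]}\norm{\zeta}_m^2+\int_s^\theta\norm{\zeta}_{m+1}^2\,\dd t\le C\eps^{-2},\qquad
		\sup_{[s,\theta]}\norm{\zeta-\phi}_2\le C\tau\eps^{-2}.
	\end{equation}

	Let $u^r$ solve \eqref{eq:sns} with $u^r(0)=u(0)$ and the additional force $r\chi'\zeta1_{[s,\theta]}$.
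	We have the deterministic bound
	\[
		\int_s^\theta\norm{\sigma^{-1}r\chi'\zeta}^2\,\dd t\le C\delta^{-4}r^2\tau^{-4}\eps^{-2}\le C\eps^2.
	\]
	By Girsanov's theorem, the laws of the paths $u^r$ and $u$ differ by at most $C\eps$ in total variation. Hence
	\begin{equation}
		\label{eq:tv}
		\Prob(u\in\mathcal{E})\le\Prob(G\cap\{u^r\in\mathcal{E}\})+C\eps.
	\end{equation}

	We now work on $G$.
	Substitution into the equation and pathwise uniqueness show that $u^r=u+r\chi\zeta$.
	Thus $u^r=u$ outside $(s,s+\tau)$, and the fields $\xi$ and $\rho(s)$ are the same for both paths.
	Normalise $\norm{\rho(s)}=1$.
	Let $\rho^r$ solve \eqref{eq:lin} along $u^r$ with $\rho^r(s)=\rho(s)$, and set $F(r):=\langle\xi,\rho^r(s+\tau)\rangle$.
	With $\xi(t):=J_{t,s+\tau}^*\xi$, computed along $u$, differentiation of $\langle\xi(t),\rho^r(t)\rangle$ gives
	\[
		F(r)-F(0)=2r\int_s^{s+\tau}\chi(t)\,\beta(\xi(t);\zeta(t),\rho^r(t))\,\dd t.
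	\]
	By \eqref{eq:growth}, \eqref{eq:prod} and \eqref{eq:adj},
	\[
		\norm{\rho^r(t)}\le C,\qquad\norm{\rho^r(t)-\rho(s)}_{-2}\le C\tau\eps^{-1},\qquad\norm{\xi(t)-\xi}_1\le C\tau\eps^{-2}.
	\]
	Note that $|\beta(\xi;\phi,\rho)|$ is bounded both by $C\norm{\xi}_1\norm{\phi}_2\norm{\rho}$ and by $C\norm{\xi}_3\norm{\phi}_2\norm{\rho}_{-2}$.
	Using also \eqref{eq:zeta}, we replace $\xi(t)$, $\zeta(t)$ and $\rho^r(t)$ in turn by $\xi$, $\phi$ and $\rho(s)$, each time with an error of at most $C\tau\eps^{-3}$. It follows that
	\[
		|F(r)-F(0)-2r\beta(\xi;\phi,\rho(s))|\le Cr\eps^3\le C\eps^{19}.
	\]

	Take $r_j:=j\eps^{17}$, $0\le j\le\eps^{-1}$.
	If $|\beta(\xi;\phi,\rho(s))|\ge\eps$, then for $j\ne k$,
	\[
		|F(r_j)-F(r_k)|\ge2\eps^{18}-C\eps^{19}>2\eps^{20}.
	\]
	The events $G\cap\{u^{r_j}\in\mathcal{E}\}$ are therefore pairwise disjoint.
	One of them has probability at most $\eps$, and \eqref{eq:tv} concludes the proof.
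\qquad\end{proof}

\begin{corollary}
	\label{cor:obs}
	Let $s\ge0$, $R\ge\delta^{-1}$ and $0<\eps\le R^{-m-1}$.
	Let $\xi_{ij}$ be measurable functions of $u|_{[s+\eps^6,\infty)}$ with $\norm{\xi_{ij}-f_{ij}}_5\le\gamma$. Then
	\[
		\Prob\Bigl(N(s)\le R,\ \ \max_{i,j}|\langle\xi_{ij},\rho(s+\eps^6)\rangle|\le\eps^{20}\norm{\rho(s)}\Bigr)\le CR^2\eps.
	\]
\end{corollary}
\begin{proof}
	Suppose that $N(s)\le R$.
	By Proposition~\ref{prop:geom}(iii), one of the fields $h=P((\Def\xi_{ij})\hat\rho(s))$ satisfies $\norm{h}^2\ge cR^{-1}$.
	Since $\norm{h}_1^2\le CR$, at least half of $\norm{h}^2$ is carried by the modes $\phi_k$ with $1+\alpha_k\le CR^2$.
	There are at most $CR^2$ such modes, so one of them satisfies
	\[
		|\beta(\xi_{ij};\phi_k,\hat\rho(s))|=|\langle h,\phi_k\rangle|\ge cR^{-3/2}\ge\eps.
	\]
	All of them obey $\norm{\phi_k}_m\le CR^m\le\eps^{-1}$.
	Apply Lemma~\ref{lem:bracket} to each triple $(i,j,k)$ and add the probabilities.
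\qquad\end{proof}

A vector that stays at high frequencies decays exponentially, whereas Corollary~\ref{cor:obs} only permits a polynomial loss.
We use this observation twice.

\begin{proposition}
	\label{prop:tail}
	For all $p\ge1$, $t\ge1$ and $R\ge\delta^{-1}$, $\Prob(N(t)>R)\le C_pR^{-p}$.
	In particular, $\E N(t)^p\le C_p\delta^{-p}$.
\end{proposition}
\begin{proof}
	We may assume that $p\ge m+1$ and, enlarging $C_p$, that $R$ is large in terms of $p$.
	Consider any $t\ge R^{-1/2}$, and put $s:=t-R^{-1/2}$ and $\eps:=R^{-2p}$.
	Define $\xi_{ij}:=J^*_{s+\eps^6,t}f_{ij}$ if this field lies within distance $\gamma$ of $f_{ij}$ in $\mathbb{H}^5$, and $\xi_{ij}:=f_{ij}$ otherwise.
	Let $G$ be the event that $\norm{u}_m\le R^{1/8}$ on $[s,t]$.
	Then $\Prob(G^c)\le C_pR^{-p}$, and by \eqref{eq:adj}, the first alternative in the definition of $\xi_{ij}$ applies on $G$.

	On $G\cap\{N(t)>R\}$, inequality \eqref{eq:dq} forces $N\ge R/2$ throughout $[s,t]$.
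	By \eqref{eq:growth},
	\[
		|\langle\xi_{ij},\rho(s+\eps^6)\rangle|=|\langle f_{ij},\rho(t)\rangle|\le Ce^{-\sqrt R/4}\norm{\rho(s)}\le\eps^{20}\norm{\rho(s)}.
	\]
	Corollary~\ref{cor:obs}, with $R^2$ in place of $R$, now gives
	\[
		\Prob(N(t)>R)\le\Prob\bigl(N(t-R^{-1/2})>R^2\bigr)+C_pR^{-p}.
	\]
	Starting from $t\ge1$, iterate this along the levels $R^{2^n}$.
	All times that occur lie in $[t-1,t]$, and $\Prob(\sup_{[t-1,t]}N>R^{2^n})\to0$.
	Summing the errors proves the claim.
\qquad\end{proof}

\begin{proposition}
	\label{prop:low}
	For all $p\ge1$ and $t\ge\delta^{-1}$, $\Prob(N(t)>2)\le C_p\delta^p$.
\end{proposition}
\begin{proof}
	We may assume that $p\ge m$ and that $\delta$ is small in terms of $p$. Put
	\[
		\eps_1:=\delta^{p+2},\quad\eps_2:=\tfrac12\delta\eps_1^{20},\quad
		s_0:=t-\delta^{-1/2},\quad s_1:=s_0+\eps_1^6,\quad s_2:=s_1+\eps_2^6.
	\]
	Let $G$ be the event that $\norm{u}_m\le\delta^{3/4}$ on $[s_0,t]$.
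	Lemma~\ref{lem:mom} gives $\Prob(G^c)\le C_p\delta^p$.

	The difference $d(s):=J_{s,t}^*e_i-e_i$ solves the adjoint equation with $d(t)=0$ and source $-Ae_i-L_u^*e_i$.
	On $G$, this source is $O(\delta^{7/4})$ in $\mathbb{H}^5$, by \eqref{eq:prod} and Proposition~\ref{prop:geom}.
	As $e^{-sA}$ maps $\mathbb{H}^5$ to $\mathbb{H}^6$ with norm at most $C(1+s^{-1/2})$,
	\[
		\sup_{[s_0,t]}\norm{d}_6\le C\delta^{-1/2}\Bigl(\delta^{3/4}\sup_{[s_0,t]}\norm{d}_6+\delta^{7/4}\Bigr),
	\]
	whence $\norm{d}_6\le C\delta^{5/4}$.
	Define $\xi_i:=J_{s_2,t}^*e_i$ if this field lies within distance $\delta^{9/8}$ of $e_i$ in $\mathbb{H}^6$, and $\xi_i:=e_i$ otherwise.
	Again, the first alternative applies on $G$.
	The fields $\xi_{ij}:=\delta^{-1}P((\Def\xi_i)e_j)$ depend only on $u|_{[s_2,t]}$ and satisfy $\norm{\xi_{ij}-f_{ij}}_5\le C\delta^{1/8}\le\gamma$.

	Apply Proposition~\ref{prop:tail} and Corollary~\ref{cor:obs} at time $s_0$, with $R=\delta^{-1}$ and $\eps=\eps_1$.
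	On $G$, outside an event of probability $C_p\delta^p$, there are $i,j$ with
	\[
		|\beta(\xi_i;e_j,\rho(s_1))|=\delta|\langle\xi_{ij},\rho(s_1)\rangle|>\delta\eps_1^{20}\norm{\rho(s_0)}\ge\eps_2\norm{\rho(s_1)},
	\]
	where the last step uses \eqref{eq:growth}.
	Next, apply Lemma~\ref{lem:bracket} at time $s_1$, with $\eps=\eps_2$, to the nine pairs $(\xi_i,e_j)$.
	Outside a further event of probability $C\eps_2$,
	\begin{equation}
		\label{eq:survive}
		\norm{\rho(t)}\ge|\langle e_i,\rho(t)\rangle|=|\langle\xi_i,\rho(s_2)\rangle|>\eps_2^{20}\norm{\rho(s_1)}.
	\end{equation}
	On $G\cap\{N(t)>2\}$, however, \eqref{eq:dq} gives $N\ge2e^{-C\delta}\ge7/4$ on $[s_0,t]$.
	Then \eqref{eq:growth} implies $\norm{\rho(t)}\le\exp(-\delta^{-1/2}/4)\norm{\rho(s_1)}$, which is incompatible with \eqref{eq:survive}.
\qquad\end{proof}

Let $t_0:=\delta^{-1}$. For a process $X$, we write
\[
	\mathcal{A}(X):=\limsup_{T\to\infty}\frac1T\int_{t_0}^{t_0+T}\E|X(t)|\,\dd t.
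\]

\begin{corollary}
	\label{cor:perp}
	We have $\mathcal{A}(\norm{\hat\rho^\perp}_1^2)\le C\delta^4$.
\end{corollary}
\begin{proof}
	By \eqref{eq:prod} and Proposition~\ref{prop:geom}(i),
	\[
		\norm{L_u\hat\rho}\le C\bigl(\delta\norm{u}+\norm{u^\perp}_1+\norm{u}_m\norm{\hat\rho^\perp}_1\bigr).
	\]
	Let $G_t:=\{N(t)\le2,\ \norm{u(t)}_m\le\delta^{1/2}\}$.
	On this event, $Q\le1$, so that $(\alpha_k-Q)^2\ge1+\alpha_k$ for $k\ge4$, and $\norm{(A-Q)\hat\rho}\ge\norm{\hat\rho^\perp}_1$.
	Using the first bound in \eqref{eq:dq} on $G_t$ and the second on its complement, we find
	\[
		\dot N+\tfrac12\norm{\hat\rho^\perp}_1^2\le C\bigl(\delta^2\norm{u}^2+\norm{u^\perp}_1^2\bigr)+C(1+\norm{u}_m^2)N1_{G_t^c}.
	\]
	For $t\ge t_0$, the first term on the right has expectation $O(\delta^4)$ by Lemma~\ref{lem:weight}.
	So does the second, by H\"older's inequality, Lemma~\ref{lem:mom} and Propositions~\ref{prop:tail} and~\ref{prop:low}.
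	Integrate in time, and use $N\ge0$ and $\E N(t_0)<\infty$.
\qquad\end{proof}

\section{Positivity of the Lyapunov exponent}
\label{sec:main}
We first treat the three-dimensional system that governs the slow modes, and then return to \eqref{eq:sns}.

\subsection{The stochastic rigid body}
Let $\Phi_t$ be the flow of Euler's rigid body equation $\dot y=b(y)$. It preserves $|y|$.
The following lemma shows that it shears every fixed direction at almost every point.

\begin{lemma}
	\label{lem:shear}
	There are an open invariant set $\Omega\subset\R^3$ of full measure and a smooth function $T>0$ on $\Omega$ such that every $y\in\Omega$ lies on a nonconstant orbit of minimal period $T(y)$.
	For every $v\ne0$, the set $\{y\in\Omega\colon\nabla T(y)\cdot v=0\}$ has measure zero.
\end{lemma}
\begin{proof}
	The assertion is invariant under linear changes of coordinates.
	The $c_i$ are nonzero and do not all have the same sign.
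	After permuting and rescaling the coordinates, we may thus assume that $b(y)=(-y_2y_3,\,y_3y_1,\,-y_1y_2)$.
	Then $I_1:=y_1^2+y_2^2$ and $I_2:=y_2^2+y_3^2$ are conserved.
	Let $\Omega:=\{I_1,I_2>0,\ I_1\ne I_2\}$.
	By the symmetry $y_1\leftrightarrow y_3$, it suffices to consider the two components where $I_1<I_2$, which are distinguished by the sign of $y_3$.
	There, the polar angle $\vartheta$ of $(y_1,y_2)$ satisfies $\dot\vartheta=y_3$, so
	\[
		T=\int_0^{2\pi}(I_2-I_1\sin^2\vartheta)^{-1/2}\,\dd\vartheta.
	\]
	The derivatives $T_j:=\partial T/\partial I_j$ satisfy $T_1>0$, $T_2<0$ and $T_1+T_2<0$, and
	\[
		\tfrac12\nabla T(y)\cdot v=T_1y_1v_1+(T_1+T_2)y_2v_2+T_2y_3v_3.
	\]
	Each component, as well as $T_1$ and $T_2$, is invariant under $y_1\mapsto-y_1$ and under $y_2\mapsto-y_2$.
	Hence this real analytic function vanishes identically on a component only if $v=0$.
\qquad\end{proof}

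For a matrix $M$, let $[M]$ denote the vector field $Mv-(v\cdot Mv)v$ on the unit sphere $S^2$.
Its divergence is $\tr M-3\,v\cdot Mv$.
On $\R^3\times S^2$, consider the split operator $\mathcal{L}_\kappa:=\kappa\mathcal{L}^1+\mathcal{L}^2$, where
\[
	\mathcal{L}^1:=b(y)\cdot\nabla_y+[b'(y)]\cdot\nabla_v,\qquad
	\mathcal{L}^2:=\tfrac12\Delta_y-\Gamma y\cdot\nabla_y-[\Gamma]\cdot\nabla_v.
\]
These are the projective lifts of the Euler part and the Ornstein-Uhlenbeck part. Set
\[
	M_\kappa(y):=\kappa b'(y)-\Gamma,\qquad\Lambda_\kappa(y,v):=v\cdot M_\kappa(y)v.
\]
Let $\mathcal{S}_\kappa$ be the set of probability measures $\pi$ on $\R^3\times S^2$ with finite second moment such that $\int\mathcal{L}_\kappa\varphi\,\dd\pi=0$ for all $\varphi\in\mathrm{C}_c^\infty$.

The next result rests on the Fisher information identity \eqref{eq:fisher} and its conflict with shear, both due to \cite{BBPS}.
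We include a proof, since Lemma~\ref{lem:shear} lets us dispense with the uniform hypoelliptic estimates used there.

\begin{proposition}
	\label{prop:top}
	As $\kappa\to\infty$, $\inf_{\pi\in\mathcal{S}_\kappa}\int\Lambda_\kappa\,\dd\pi\to\infty$.
\end{proposition}
\begin{proof}
	Write $\mathcal{L}_\kappa=\frac12\Delta_y+X\cdot\nabla$.
	The bracket of $\partial_{y_k}$ with $X$ is the sum of a vector field on $\R^3$ and the field $\kappa[H_k]$ on $S^2$, where $H_k:=\partial_kb'$ is a constant matrix.
	In terms of matrix units,
	\[
		H_3=c_1E_{12}+c_2E_{21},\qquad H_1H_2-H_2H_1=c_3(c_2E_{21}-c_1E_{12}),
	\]
	and cyclically.
	The $H_k$ therefore generate $\mathfrak{sl}_3(\R)$, and the $\partial_{y_k}$, $X$ and their brackets span every tangent space.
	By H\"ormander's theorem \cite{Hor}, each $\pi\in\mathcal{S}_\kappa$ has a smooth density $f$, which solves $\dv(fX)=\frac12\Delta_yf$.

	Let $0\le\theta_n\in\mathrm{C}_c^\infty(0,\infty)$ increase to $1$, and define $\Theta_n$ by $\Theta_n''(r)=\theta_n(r)/r$ and $\Theta_n=0$ near zero. Then
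	\[
		\dv(\Theta_n(f)X)+\bigl(f\Theta_n'(f)-\Theta_n(f)\bigr)\dv X=\tfrac12\Delta_y\Theta_n(f)-\tfrac12\Theta_n''(f)|\nabla_yf|^2.
	\]
	Integrate against a cutoff at $|y|\sim R$.
	As $0\le\Theta_n(f)\le C_nf$ and $X$ grows at most quadratically, the two terms in divergence form disappear when $R\to\infty$.
	Moreover, $r\Theta_n'(r)-\Theta_n(r)=\int_0^r\theta_n$ increases to $r$, and $\dv X=-2\tr\Gamma-3\Lambda_\kappa$.
	Letting $n\to\infty$, we obtain
	\begin{equation}
		\label{eq:fisher}
		\frac12\int_{\{f>0\}}\frac{|\nabla_yf|^2}{f}=2\tr\Gamma+3\int\Lambda_\kappa\,\dd\pi.
	\end{equation}

	Suppose now that $\kappa_n\to\infty$ and $\pi_n\in\mathcal{S}_{\kappa_n}$, with $\int\Lambda_{\kappa_n}\,\dd\pi_n$ bounded above.
	As in Lemma~\ref{lem:weight}, the Euler part annihilates functions of $|y|$.
	Testing with radial truncations of $|y|^2$ thus gives $2\int\Gamma y\cdot y\,\dd\pi_n=3$, whatever the value of $\kappa_n$.
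	Along a subsequence, $\pi_n$ converges weakly to a probability measure $\pi$, and $\int\mathcal{L}^1\varphi\,\dd\pi=0$ for $\varphi\in\mathrm{C}_c^\infty$.
	The flow of $\mathcal{L}^1$,
	\[
		\Psi_t(y,v)=\Bigl(\Phi_t(y),\frac{\Phi_t'(y)v}{|\Phi_t'(y)v|}\Bigr),
	\]
	preserves $\mathrm{C}_c^\infty$, and therefore leaves $\pi$ invariant.

	By \eqref{eq:fisher} and the Cauchy-Schwarz inequality, the $y$-gradients of the densities of $\pi_n$ are bounded in $L^1$.
	Translation by $h\in\R^3$ in the variable $y$ thus changes $\pi_n$, and hence $\pi$, by at most $C|h|$ in total variation.
	Let $F(y,v):=\min(1,|\nabla T(y)\cdot v|)$ for $y\in\Omega$, let $F:=0$ otherwise, and set $Z:=\{F=0\}$.
	By Lemma~\ref{lem:shear} and Fubini's theorem, $\pi(Z+h)=0$ for almost every $h$.
	Letting $h\to0$ shows that $\pi(Z)=0$, so $\int F\,\dd\pi>0$.

	On the other hand, differentiation of $\Phi_{nT(y)}(y)=y$ yields
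	\[
		\Phi_{nT(y)}'(y)v=v-n(\nabla T(y)\cdot v)\,b(y).
	\]
	For $(y,v)\notin Z$, it follows that $|\Phi_t'(y)v|\to\infty$ as $t\to\infty$.
	Since $T$ is conserved, $\nabla T(\Phi_t(y))\cdot\Phi_t'(y)v$ is constant in $t$, and so $F(\Psi_t(y,v))\to0$.
	Invariance and dominated convergence give $\int F\,\dd\pi=0$, a contradiction.
\qquad\end{proof}

\subsection{The Navier-Stokes equations}
We can now prove the main result.

\begin{theorem}
	\label{thm:main}
	Let $a_1,a_2,a_3$ be pairwise distinct with sum zero, let $m\ge6$ be an integer, and let $\lambda$ be the top Lyapunov exponent \eqref{eq:lyap} of \eqref{eq:sns} on $\Sigma_\delta$.

	{\rm(i)} There is $\kappa_0>0$ such that $\lambda<0$ for all $\kappa\le\kappa_0$ and all small $\delta>0$.

	{\rm(ii)} For every $\ell>0$, there is $\kappa_1>0$ with the following property.
	For every $\kappa_2\ge\kappa_1$, there exists $\delta_0>0$ such that
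	\[
		\lambda\ge\ell\delta^2>0\qquad\text{for all $\kappa\in[\kappa_1,\kappa_2]$ and $\delta\in(0,\delta_0]$}.
	\]
\end{theorem}
\begin{proof}
	By Ladyzhenskaya's inequality, $|\beta(u;\hat\rho,\hat\rho)|\le C\norm{\Def u}(1+Q^{1/2})$.
	For every solution of \eqref{eq:lin}, the identity in \eqref{eq:growth} therefore gives
	\[
		\frac{\dd}{\dd t}\log\norm{\rho}\le-\tfrac12\alpha_1+C\bigl(\norm{\Def u}+\norm{\Def u}^2\bigr).
	\]
	By \eqref{eq:balance}, $\lambda\le-c\delta^2+C(\kappa\delta^2+\kappa^2\delta^4)$, with constants independent of $\kappa$. This proves (i).

	For (ii), use Proposition~\ref{prop:top} to choose $\kappa_1$ such that $\int\Lambda_\kappa\,\dd\pi\ge\ell+1$ for all $\kappa\ge\kappa_1$ and $\pi\in\mathcal{S}_\kappa$.
	For $\kappa\in[\kappa_1,\kappa_2]$ and $\rho(t)=J_{0,t}e_1$, define $\R^3$-valued processes by
	\[
		Y_i:=(\kappa\delta)^{-1}\langle u,e_i\rangle,\qquad V_i:=\langle\hat\rho,e_i\rangle.
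	\]
	The martingale part of $Y$ has covariance $\delta^2(I+O(\delta^2))\,\dd t$.
	By \eqref{eq:ibp} and Proposition~\ref{prop:geom}, the drift of $Y_i$ is
	\begin{align*}
		&(\kappa\delta)^{-1}\bigl(\beta(e_i;u,u)-\langle Au,e_i\rangle\bigr)\\
		&\qquad=\delta^2(\kappa b(Y)-\Gamma Y)_i+O\bigl(\delta^2\norm{u}+\delta\norm{u}^2+\norm{u}\norm{u^\perp}\bigr).
	\end{align*}
	In the same way, after polarising Proposition~\ref{prop:geom}(ii),
	\begin{align*}
		\norm{\rho}^{-1}\langle\dot\rho,e_i\rangle
		&=2\beta(e_i;u,\hat\rho)-\langle A\hat\rho,e_i\rangle\\
		&=\delta^2(M_\kappa(Y)V)_i+O\bigl(\delta^3+\delta^2\norm{u}+\delta\norm{u^\perp}+\delta\norm{u}\norm{\hat\rho^\perp}\bigr),\\
		\norm{\rho}^{-1}\langle\dot\rho,\hat\rho^\perp\rangle
		&=2\beta(\hat\rho^\perp;u,\hat\rho)-\langle A\hat\rho^\perp,\hat\rho^\perp\rangle
		=O\bigl(\norm{u}_m\norm{\hat\rho^\perp}_1+\norm{\hat\rho^\perp}_1^2\bigr).
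	\end{align*}
	By Lemmas~\ref{lem:weight} and~\ref{lem:mom}, Corollary~\ref{cor:perp} and the Cauchy-Schwarz inequality, each of these three error terms $r$ satisfies $\mathcal{A}(r)\le C\delta^3$.
	As $\hat\rho=\sum_iV_ie_i+\hat\rho^\perp$ and $|V|\le1$, we conclude that
	\begin{align}
		\label{eq:fk}
		\frac{\dd}{\dd t}\log\norm{\rho}&=\delta^2\Lambda_\kappa(Y,V)+r_1,\\
		\notag
		\dot V&=\delta^2\bigl(M_\kappa(Y)V-\Lambda_\kappa(Y,V)V\bigr)+r_2,
	\end{align}
	with $\mathcal{A}(r_1)+\mathcal{A}(r_2)\le C\delta^3$.
	Here, $\Lambda_\kappa$ and $\mathcal{L}_\kappa$ are extended to $v\in\R^3$ by the same formulas.

	By Lemma~\ref{lem:weight}, $\E\exp(\eta\kappa^2|Y|^2)\le C$.
	The laws of $(Y(t),V(t))$, averaged over $[t_0,t_0+T]$, thus have a weak limit point $\pi_{\delta,\kappa}$ as $T\to\infty$, which obeys the same bound.
	Since $\norm{J_{t_0,t_0+T}}\ge\norm{\rho(t_0+T)}/\norm{\rho(t_0)}$, stationarity, \eqref{eq:lyap} and \eqref{eq:fk} imply
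	\begin{equation}
		\label{eq:lower}
		\delta^{-2}\lambda\ge\int\Lambda_\kappa\,\dd\pi_{\delta,\kappa}-C\delta.
	\end{equation}
	Averaging It\^o's formula for $\varphi(Y,V)$, $\varphi\in\mathrm{C}_c^\infty(\R^6)$, and using $1-|V|^2=\norm{\hat\rho^\perp}^2$, we also obtain
	\begin{equation}
		\label{eq:almost}
		\Bigl|\int\mathcal{L}_\kappa\varphi\,\dd\pi_{\delta,\kappa}\Bigr|\le C_\varphi\delta,\qquad
		\int(1-|v|^2)\,\dd\pi_{\delta,\kappa}\le C\delta^4.
	\end{equation}

	If (ii) were false, there would be sequences $\delta_n\to0$ and $\kappa^{(n)}\to\kappa\in[\kappa_1,\kappa_2]$ along which $\lambda<\ell\delta_n^2$.
	By the uniform Gaussian bound, a subsequence of the measures $\pi_{\delta_n,\kappa^{(n)}}$ converges weakly, together with all moments, to a probability measure $\pi$.
	By \eqref{eq:almost}, $\pi$ is carried by $\R^3\times S^2$ and belongs to $\mathcal{S}_\kappa$.
	Now \eqref{eq:lower} gives $\ell\ge\int\Lambda_\kappa\,\dd\pi\ge\ell+1$, which is absurd.
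\qquad\end{proof}

The theorem can be restated for a fixed force and varying viscosity.

\begin{corollary}
	Let $R>1$. For every sufficiently small $\delta>0$, there is $\nu_*>0$ such that the top Lyapunov exponent of
	\[
		\dd u=-\nu Au\,\dd t-B(u,u)\,\dd t+(1+A)^{-(m+1)/2}\,\dd W
	\]
	on $\Sigma_\delta$ is positive for all $\nu\in[\nu_*/R,\nu_*]$. It is negative for all sufficiently large $\nu$.
\end{corollary}
\begin{proof}
	The process $\nu^{-1}u(t/\nu)$ solves \eqref{eq:sns} with $\kappa=\delta^{-2}\nu^{-3/2}$, and the exponents differ by the factor $\nu$.
	Apply Theorem~\ref{thm:main} with $\kappa_2=R^{3/2}\kappa_1$.
\qquad\end{proof}

\section{Conclusion}
\label{sec:concl}
The stochastic Navier-Stokes equations on nearly round triaxial ellipsoids undergo a transition to Eulerian chaos.
The expansion is produced by the three slowest modes, for which the ratio of inertial to viscous forces is of order $\kappa$, although the velocity itself is only of order $\kappa\delta$.
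The noise on the remaining modes ensures that infinitely many contracting directions do not destroy it.

Positivity for all small viscosities on a fixed surface remains open, as does the case of the flat torus, whose Killing fields do not interact.
Forcing on finitely many modes would require a replacement for Lemma~\ref{lem:bracket}, where we invert the noise covariance.

\Appendix
\section{Proof of Proposition~\ref{prop:geom}}
Let $g_0$ be the round metric on $S^2$, and $\mathcal{H}_l$ the space of spherical harmonics of degree $l$.
We write $\nabla^\perp$ for the rotated gradient, so that $\curl\nabla^\perp=\Delta$, and $\mathring\nabla^2$ for the trace-free Hessian of $g_0$.
On the round sphere, $A$ acts on $\nabla^\perp\mathcal{H}_l$ as multiplication by $l(l+1)-2$.
Its kernel consists of the rotations, with orthonormal basis $e_i^0:=c_0\nabla^\perp x_i$ for a suitable $c_0>0$.

\begin{lemma}
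	\label{lem:curl}
	For $p\in\mathcal{H}_2$ and $h\in\mathcal{H}_1$, we have $\curl((\mathring\nabla^2p)\nabla^\perp h)=(\Delta+8)(ph)$ on the round sphere.
\end{lemma}
\begin{proof}
	The field $e:=\nabla^\perp h$ is Killing, and $\nabla^2h=-hg_0$. Hence
	\[
		(\nabla^2p)e=\nabla(e\cdot\nabla p)+\nabla_{\nabla p}e=\nabla(e\cdot\nabla p)-h\nabla^\perp p.
	\]
	As $\mathring\nabla^2p=\nabla^2p+3pg_0$, the curl in question equals
	$\dv(3p\nabla h-h\nabla p)=2\nabla p\cdot\nabla h=(\Delta+8)(ph)$.
\qquad\end{proof}

{\em Proof of Proposition~\ref{prop:geom}}.
All expansions below hold in every Sobolev norm.
Let $q:=\sum_ia_ix_i^2\in\mathcal{H}_2$.
The linear parametrisation of $\Sigma_\delta$ induces on $S^2$ the metric
\[
	g_0+2\delta\sum_ia_i\,\dd x_i^2+O(\delta^2)=g_0+\delta(\mathring\nabla^2q-qg_0)+O(\delta^2),
\]
whose area density is $1-\delta q+O(\delta^2)$.
Moser's construction \cite{Moser} provides diffeomorphisms, smooth in $\delta$, that make the area form a constant multiple of the round one.
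Their generator at $\delta=0$ is $-\frac16\nabla q$, which contributes $-\frac13\mathring\nabla^2q+qg_0$ to the first order term.
We may therefore identify $\Sigma_\delta$ with $S^2$, endowed with
\[
	g=g_0+\tfrac23\delta\,\mathring\nabla^2q+O(\delta^2),
\]
in such a way that the divergence-free fields do not depend on $\delta$.
The operators $A$, $B$ and $P$ depend smoothly on $\delta$.
By the min-max principle, $\alpha_3\to0$ and $\alpha_4\to4$.

As $\Def e$ is half the Lie derivative of $g$ along $e$,
\[
	\Def e_i^0=\delta S_i+O(\delta^2),\qquad S_i:=\tfrac13\mathring\nabla^2p_i,\qquad p_i:=e_i^0\cdot\nabla q.
\]
Here $p_1=2c_0(a_2-a_3)x_2x_3$, and cyclically.
On the round sphere, $\dv\mathring\nabla^2p=\frac12\nabla(\Delta+2)p$ is a gradient, so $Ae_i^0=O(\delta^2)$.
Since $\alpha_4\ge3$, it follows that $\Pi e_i^0=e_i^0+O(\delta^2)$.
Let $e_1,e_2,e_3$ be the Gram-Schmidt orthonormalisation of the $\Pi e_i^0$, whose Gram matrix is $I+O(\delta)$. Then
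\[
	e_i=e_i^0+O(\delta),\qquad\Def e_i=\delta S_i+O(\delta^2).
\]
For a Killing field $e$, $\nabla_ee=-\frac12\nabla|e|^2$ is a gradient.
Polarisation gives $L_{e_i}e_j=O(\delta)$, which proves (i).

The first expansion in (ii) holds with $\Gamma_{ij}:=2\int_{S^2}S_i:S_j$.
The $p_i$ are linearly independent because the $a_i$ are distinct, and $\mathring\nabla^2$ is injective on $\mathcal{H}_2$.
Thus $\Gamma$ is positive definite, and the bounds on $\alpha_1$ and $\alpha_3$ follow.
The second expansion holds with $b_i(y):=\int_{S^2}S_i(\nabla^\perp h,\nabla^\perp h)$, where $h:=c_0\,y\cdot x$.
By Lemma~\ref{lem:curl},
\[
	b_i(y)=-\frac13\int_{S^2}h\,(\Delta+8)(p_ih)=-2\int_{S^2}p_ih^2.
\]
Hence $b_1(y)=c_*(a_2-a_3)y_2y_3$, and cyclically, with $c_*=-8c_0^3\int_{S^2}x_2^2x_3^2\ne0$.
This proves (ii).

For (iii), note that $f_{ij}=f_{ij}^0+O(\delta)$, where $f_{ij}^0:=P(S_ie_j^0)$ is computed on the round sphere.
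Together with $\mathcal{H}_1$, the products $p_ix_j$ span $\mathcal{H}_1\oplus\mathcal{H}_3$.
Indeed, they give all cubic monomials except the $x_j^3$, and $x_1^3=x_1-x_1x_2^2-x_1x_3^2$ on $S^2$.
As $\Delta+8=-4$ on $\mathcal{H}_3$, Lemma~\ref{lem:curl} shows that the $f_{ij}^0$ span $\nabla^\perp\mathcal{H}_3$ modulo rotations.

We claim that at each $x\in S^2$, the nine pairs
\begin{equation}
	\label{eq:jets}
	\bigl(\Def f_{ij}^0(x),\ \dv\Def f_{ij}^0(x)\bigr)
\end{equation}
span the four-dimensional space of pairs of a trace-free symmetric tensor and a tangent vector.
Rotations have no deformation, so it suffices to prove this for the fields $\xi=\nabla^\perp r$, $r\in\mathcal{H}_3$, and by symmetry only at the north pole.
For these fields, $\dv\Def\xi=-5\xi$.
At the pole, the harmonics $x_1(5x_3^2-1)$ and $x_2(5x_3^2-1)$ have vanishing Hessians and independent gradients.
The harmonics $x_1x_2x_3$ and $(x_1^2-x_2^2)x_3$ have vanishing gradients and independent trace-free Hessians.
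The claim follows.

Let now $\Xi_{ij}:=\Def\xi_{ij}$, computed with $g$. These tensors are trace-free.
By compactness and the embedding $H^5\subset\mathrm{C}^3$, the spanning property of \eqref{eq:jets} holds uniformly for the pairs $(\Xi_{ij},\dv\Xi_{ij})$ if $\gamma$ and $\delta$ are small.
For a trace-free symmetric tensor $\Xi$, the product rule gives
\[
	\curl(\Xi\rho)=(\dv\Xi)_2\rho_1-(\dv\Xi)_1\rho_2+\sum_k\bigl(\Xi_{2k}\nabla_1\rho_k-\Xi_{1k}\nabla_2\rho_k\bigr)
\]
in an oriented orthonormal frame.
At each point, we can form linear combinations in which $\Xi$ vanishes and $\dv\Xi$ is any prescribed vector.
Choosing the coefficients of least Euclidean norm, we obtain vector fields $Z_{ij}$, bounded in $\mathrm{C}^1$ and independent of $\rho$, such that
\[
	\rho=\sum_{i,j}\curl(\Xi_{ij}\rho)\,Z_{ij}.
\]
Multiplying by $\rho$ and integrating by parts, we arrive at
\[
	\norm{\rho}^2=-\sum_{i,j}\bigl\langle P(\Xi_{ij}\rho),\nabla^\perp g(Z_{ij},\rho)\bigr\rangle\le C\norm{\rho}_1\max_{i,j}\norm{P(\Xi_{ij}\rho)},
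\]
which is (iii). \qquad\endproof

\end{document}
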